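\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cyc}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mass}{\mathbf{M}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Vol}{Vol}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Weyl laws for the volume spectrum of integral cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the volume spectrum of cycles with integer coefficients, in any even codimension. We prove that it obeys a Weyl law on Euclidean domains. On closed oriented manifolds we prove a Weyl law for sweepouts that satisfy a filling estimate, which would be automatic for cycles modulo two. Without this condition, we show that the normalized widths lie asymptotically between two dimensional constants. The proofs rest on a simultaneous minimization theorem. If the members of an $m$-parameter family of integral $k$-cycles in an $n$-manifold can be made small one at a time, by changing them in a set of volume $v$, then they can be made small continuously, up to a factor $1+\eps$ and an error of order $m^{(n-k)/n}v^{k/n}$.
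\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of the Laplace operator are min-max values of the Dirichlet energy. Gromov proposed to replace functions by $k$-dimensional cycles, energy by mass, and the dimension of a space of test functions by a cup length \cite{gromov88,gromov03}. The resulting widths $\omega_p$ form the volume spectrum. He conjectured that on an $n$-dimensional space they follow a Weyl law: $\omega_p$ should be asymptotic to a universal multiple of $\Vol^{k/n}p^{d/n}$, where
\[
d:=n-k.
\]

For cycles modulo two this is now understood. Gromov and Guth determined the order of growth \cite{gromov03,guth}. Liokumovich, Marques and Neves proved the Weyl law for hypersurfaces, and for Euclidean domains in all codimensions \cite{lmn}. Guth and Liokumovich \cite{gl} and Staffa \cite{staffa} treated one-dimensional cycles, and the recent preprint \cite{recent} covers the remaining cases.

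These results depend on cancellation. A chain modulo two in the skeleton of a grid has no more mass than the skeleton. Hence a null-homologous cycle modulo two of large mass $L$ bounds a chain of mass $O(L^{(d-1)/d})$, see \cite[Section 1.2]{gl}. For $L$ of order $p^{d/n}$, the filling volume therefore satisfies
\begin{equation}
\label{eq:balanced}
\Fill(T)\leq D\,p^{(d-1)/n}
\end{equation}
with $D$ independent of $p$. The multiples of a fixed cycle show that nothing of the kind holds for integer coefficients.

Integral cycles have a volume spectrum of their own when $d$ is even, which we recall in Definition \ref{de:widths}. Algebraic families give upper bounds for it in special cases, such as complex hypersurfaces. Shibata \cite{shibata}, who obtains Weyl laws from Abelian Higgs min-max theory, records that the Weyl law for integral cycles is open in general already in codimension two. From here on, $\omega_p$ refers to integral cycles. Our first result settles the question for Euclidean domains.

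\begin{theorem}
\label{th:domains}
Let $k\geq1$ and let $d=n-k\geq 2$ be even. There is a constant $\alpha=\alpha(n,k)\in(0,\infty)$ such that for every bounded connected open set $\Omega\subset\R^n$ whose boundary has measure zero,
\[
\lim_{p\to\infty}p^{-d/n}\omega_p(\Omega)=\alpha\Vol(\Omega)^{k/n}.
\]
\end{theorem}

On a closed manifold $M$, let $\omega_p^D(M)$ be the width computed with sweepouts whose members satisfy (\ref{eq:balanced}). Modulo two, this would be the ordinary width for large $D$.

\begin{theorem}
\label{th:closed}
Let $k$ and $d$ be as above. There is a constant $\beta=\beta(n,k)\in[\alpha,\infty)$ such that for every closed, connected, oriented Riemannian $n$-manifold $M$,
\[
\lim_{D\to\infty}\liminf_{p\to\infty}\frac{\omega^D_p(M)}{p^{d/n}}
=\lim_{D\to\infty}\limsup_{p\to\infty}\frac{\omega^D_p(M)}{p^{d/n}}
=\beta\Vol(M)^{k/n}.
\]
Moreover,
\[
\alpha\Vol(M)^{k/n}\leq\liminf_{p\to\infty}\frac{\omega_p(M)}{p^{d/n}}
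\leq\limsup_{p\to\infty}\frac{\omega_p(M)}{p^{d/n}}\leq\beta\Vol(M)^{k/n}.
\]
\end{theorem}

We do not know whether $\alpha=\beta$. Thus, for the unconstrained widths of a closed manifold, we obtain the sharp order with universal constants, but we do not prove that the limit exists.

Our strategy comes from Portegies' proof that eigenvalues are upper semicontinuous under flat convergence without loss of mass \cite{portegies}. He keeps almost optimal test functions on finitely many separated, almost linear pieces that exhaust most of the volume. He then extends them over the remainder, at a cost that is small because the remainder has small volume. We do the same with sweepouts. For functions, the extension is provided by the Lipschitz extension theorem. For cycles we use the following result, in which $G_\delta$ denotes the open $\delta$-neighborhood of $G$, and families are continuous in mass.

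\begin{theorem}[Simultaneous minimization]
\label{th:minimization}
Let $1\leq k<n$ and $\eps>0$. There are constants $C=C(n)$ and $C_\eps=C(n,\eps)$, and for every closed Riemannian $n$-manifold $M$ a number $s_0=s_0(M,\eps)>0$, with the following property.

Let $F$ be a family of integral $k$-cycles in $M$, parametrized by a compact polyhedron $X$ of dimension at most $m$, where $m\geq1$. Let $G\subset M$ be compact. Suppose that for each $x\in X$ there is a finite real linear combination $W_x$ of integral $(k+1)$-currents supported in $G$ such that
\[
\Mass(F(x)+\partial W_x)\leq A .
\]
Then for $0<s\leq s_0$, the family $F$ is homotopic to a family $F'$ of integral cycles that agrees with $F$ outside $G_{Cs}$ and satisfies
\[
\Mass(F'(x))\leq A':=(1+\eps)A+C_\eps\left(s^{-d}\Vol(G_{Cs})+m s^k\right).
\]
If in addition $\Fill(F(x)+\partial W_x)\leq A_\flat$ for all $x$, then $\Fill(F'(x))\leq A_\flat+sA'$.
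\end{theorem}

The currents $W_x$ need not depend continuously on $x$, and neither their masses nor the masses of the original cycles enter the estimate. Taking $G=M$ and $A=0$, we see that every $m$-parameter family of null-homologous integral cycles can be deformed to one of mass $O(m^{d/n})$.

The proof modifies the cycles in many disjoint balls, at increasing scales. For each parameter, at most $m$ of the modifications in one step are unfinished. Playing disjoint regions against the dimension of the parameter space is an idea from the combinatorial argument of Almgren and Pitts \cite{pitts}. Deformations with a mass bound independent of an auxiliary filling also appear, modulo two, in \cite{recent}. In place of cancellation we take real convex combinations and round them. Rounding cellular coefficients is a familiar device in quantitative topology, see for instance \cite{cdmw}. Here it has to be done continuously, and with a factor close to one. The Lusternik--Schnirelmann and packing arguments that we use are those of \cite{gromov03,guth,lmn}.

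Section \ref{se:background} fixes the definitions. We construct the modification in one ball in Section \ref{se:ball}, and iterate it in Section \ref{se:minimization} to prove Theorem \ref{th:minimization}. Sections \ref{se:domains} and \ref{se:closed} contain the proofs of Theorems \ref{th:domains} and \ref{th:closed}. Section \ref{se:examples} illustrates the hypotheses with two examples.

\section{Background}
\label{se:background}

The letter $C$ denotes constants that depend only on $n$ and may change from line to line. We write $|\nu|$ for the total mass of a measure $\nu$.

\subsection{Currents}

Our reference is \cite{federer}. Normal currents have real coefficients. We write $\|T\|$ for the mass measure of $T$, and $\mathbf{N}(T)=\Mass(T)+\Mass(\partial T)$. Besides slicing, we use the following facts.

\begin{enumerate}
\item[(F1)] Let $T$ be a normal current in $\R^n$, and let $T'$ be an average of translates of $T$ by vectors of length at most $t$. Then $T-T'=R+\partial\Lambda$, where $\Mass(R)\leq t\Mass(\partial T)$ and $\Mass(\Lambda)\leq t\Mass(T)$. The supports stay within distance $t$ of the support of $T$ \cite[4.1.18]{federer}.

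\item[(F2)] Let $h>0$, and let at most four compactly supported normal currents $T_i$ in $\R^n$ be given. On the linear span of the $T_i$ and $\partial T_i$ there are linear maps $P$ and $H$ with
\[
T=PT+\partial HT+H\partial T .
\]
The current $PT$ is a real combination of cells of a cubical grid of mesh $h$. Both maps preserve integrality and move supports by at most $Ch$. Moreover,
\[
\Mass(PT_i)\leq C\left(\Mass(T_i)+h\Mass(\partial T_i)\right),\qquad \Mass(HT_i)\leq Ch\Mass(T_i).
\]
This is the deformation theorem \cite[4.2.9]{federer}, with the translation in its proof chosen for all the given currents at once.

\item[(F3)] Let $T$ be an integral current of dimension less than $n$, and fix an $n$-cube. For almost every center in the cube, the radial retraction onto the boundary of the cube, extended by the identity outside, takes $T$ to an integral current and commutes with $\partial$ (cf.\ \cite[4.2.2]{federer}).

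\item[(F4)] An integral $(k+1)$-current in a closed manifold can be approximated in $\mathbf{N}$ by integral currents $W$, supported in a given neighborhood of its support, for which $r^{-k-1}\|W\|(B(y,r))$ and $r^{-k}\|\partial W\|(B(y,r))$ are bounded in $y$ and $r$. This follows from the approximation theorem \cite[4.2.20]{federer}, after cutting the current into pieces that lie in charts.

\item[(F5)] In a closed manifold $M$, an integral cycle $T$ of sufficiently small mass bounds an integral current of mass at most $C(M)\Mass(T)$ \cite[4.4.2]{federer}.
\end{enumerate}

\subsection{Sweepouts and widths}

Let $\Omega$ be a closed, connected, oriented Riemannian manifold or a bounded connected open subset of $\R^n$. We denote by $\Cyc_k(\Omega)$ the group of integer rectifiable $k$-currents in $\Omega$ that have finite mass and no boundary in $\Omega$. For an open set these are the relative cycles. We put
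\[
\Fill(T):=\inf\{\Mass(W)\,|\,W\text{ is a real current in }\Omega,\ \partial W=T\text{ in }\Omega\}.
\]
In the open unit cube, radial homotopy from a suitable center gives $\Fill(T)\leq C\Mass(T)$. So $\Fill$ is continuous in mass there.

A \emph{family} is a map $\Phi:X\to\Cyc_k(\Omega)$ on a compact polyhedron that is continuous in the mass norm. Modulo two, this choice of topology gives the usual widths \cite[Corollary 2.13]{lmn}.

Almgren's gluing construction \cite{almgren} assigns to a family a class $\lambda(\Phi)\in H^d(X;\Z)$, see also \cite{guth} and \cite[Section 2.5]{lmn}. One restricts the cycles to a small positively oriented cube and triangulates $X$ finely. The values at the vertices extend to a chain map that sends $j$-simplices to $(k+j)$-dimensional chains of small mass. The multiplicity of the $n$-dimensional chains at a generic point is a cocycle, which represents $\lambda(\Phi)$. We use the following standard properties.

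\begin{enumerate}
\item[(L1)] The class is natural in $X$, additive in $\Phi$, and invariant under homotopies, even if these are continuous only in the flat topology.
\item[(L2)] It is preserved by restriction to connected open subsets and by orientation preserving bi-Lipschitz identifications.
\item[(L3)] In the unit cube, it vanishes if all masses are below a positive dimensional constant.
\item[(L4)] The flat-continuous family of planes $(0,1)^k\times\{\theta\}$, parametrized by $[0,1]^d/\partial[0,1]^d=S^d$, gives a generator of $H^d(S^d;\Z)$.
\end{enumerate}

Fix one of the coefficient rings $\Z$, $\mathbb{Q}$ or $\Z/q$, with $q\geq2$. All results hold for each choice, although $\alpha$ and $\beta$ may depend on it. The cycles always have integer coefficients.

\begin{definition}
\label{de:widths}
A family $\Phi$ is a $p$-sweepout if $\lambda(\Phi)^p\neq0$ in cohomology with the chosen coefficients. The $p$-width is
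\[
\omega_p(\Omega):=\inf_\Phi\max_{x}\Mass(\Phi(x)),
\]
where $\Phi$ ranges over all $p$-sweepouts. For $\omega_p^D(\Omega)$ we admit only those $p$-sweepouts all of whose members satisfy (\ref{eq:balanced}).
\end{definition}

The restriction of a $p$-sweepout to a suitable component of the $pd$-skeleton of $X$ is again a $p$-sweepout. So we may always assume that $X$ is connected and has dimension $pd$.

\section{Modifying a cycle in a ball}
\label{se:ball}

Let $F$ be an integral cycle and $S=F+\partial W$ a real cycle. In this section we replace $F$, inside one ball, by an integral approximation of $S$. Throughout, $\eps>0$ is smaller than a suitable dimensional constant, $r>0$, and
\begin{equation}
\label{eq:scales}
\rho:=\eps r,\qquad\delta:=3\eps^2r .
\end{equation}

\subsection{Integral approximation of a real current}

\begin{lemma}
\label{le:approx}
Let $S$ be a normal $k$-current supported in the closed ball of radius $2r$ about $0\in\R^n$, with $\Mass(S)+r\Mass(\partial S)\leq L$. Then $S=Z+R+\partial\Lambda$, where $Z$, $R$ and $\Lambda$ are supported in $B(0,3r)$, the current $Z$ is integral, and
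\begin{gather*}
\|Z\|(E)\leq\|S\|(E_{2\eps^2r})\quad\text{for every Borel set }E,\\
\Mass(\partial Z)\leq C\eps^{-3}L/r,\qquad
\Mass(R)+\Mass(\Lambda)/\rho\leq C(\eps L+\eps^{-4d}r^k).
\end{gather*}
\end{lemma}

\begin{proof}
We change $S$ several times by a term $R+\partial\Lambda$, and call $\Mass(R)+\Mass(\Lambda)/\rho$ the cost of the change. Put $\tau=\eps^3r$ and $\kappa=\eps^4r$.

First mollify $S$ at scale $\eps^2r$. By (F1) this costs at most $C\eps L$. The result is a smooth $k$-vector field $S_*$ with $\int|\nabla S_*|\leq CL/(\eps^2r)$. On each open cube $c$ of a grid of mesh $\tau$, replace $S_*$ by its average. By the Poincar\'e inequality, this costs at most $C\eps L$.

The average on $c$ is a sum of at most $\binom nk$ simple $k$-vectors whose lengths add up to its mass norm \cite[1.8.1]{federer}. Let $\xi$ be one of them, and let $\Pi$ be its oriented plane. Tile $\Pi^\perp$ by $d$-cubes $e$ of side $\kappa$ and center $y_e$, and consider the convex sets
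\[
\Pi_e:=\{z\in\Pi\,|\,e+z\subset c\}.
\]
At most $C(\tau/\kappa)^d$ of them are nonempty. Each has volume at most $C\tau^k$ and boundary volume at most $C\tau^{k-1}$. The prisms $e+\Pi_e$ have disjoint interiors, and they cover all points of $c$ at distance more than $\sqrt n\,\kappa$ from $\partial c$. Deleting the field $\xi$ on the rest of $c$ therefore costs at most $C\eps|\xi|\tau^n$.

On a prism, the field $\xi$ is an average of translates of the plate $y_e+\Pi_e$, taken with multiplicity $|\xi|\kappa^d$. Replace it by this plate. By (F1), the cost for all prisms together is again at most $C\eps|\xi|\tau^n$. Since the sum of $|\xi|\tau^n$ over all $\xi$ and $c$ is at most $L$, the last two steps cost at most $C\eps L$.

Finally, round the multiplicity of every plate down to an integer, and call the result $Z$. The cost is at most
\[
C(r/\tau)^n(\tau/\kappa)^d\tau^k=C\eps^{-4d}r^k .
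\]
The boundaries of the plates have total mass at most $CL/\tau$. The measure $\|Z\|$ is concentrated on the open cubes, and $\|Z\|(c)\leq\|S_*\|(c)$ for each of them. Summing over the cubes that meet $E$ gives the bound on $\|Z\|(E)$, because $\sqrt n\,\tau<\eps^2r$.
\end{proof}

\subsection{The replacement}

Let $M$ be a closed manifold and $U=B(y,4r)\subset M$. We assume that $r^2/\eps$ is so small that normal coordinates on $U$ change distances and masses by a factor of at most $1+\eps$. To an integral $k$-cycle $F$ and a normal $(k+1)$-current $W$ we associate the measure
\[
\mu(F,W):=\|F\|+\rho^{-1}\|W\| .
\]

\begin{lemma}
\label{le:replace}
Put $S=F+\partial W$, $\mu=\mu(F,W)$ and $L=(\mu+\|S\|)(U)$. There exist a ball $B=B(y,t)$ with $r<t<2r$, an integral $(k+1)$-current $V$ and a normal $(k+1)$-cycle $Y$ supported in $U$, and measures $\sigma$ and $\nu$ on $U$, such that
\begin{align}
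\mu(F+\partial V,\,W-V-Y)&\leq\mu\llcorner(M\setminus B_\delta)+\sigma+\nu,\label{eq:r1}\\
\sigma(E)&\leq\|S\|(E_\delta\cap B)\quad\text{for every Borel set }E,\label{eq:r2}\\
|\nu|&\leq C(\eps L+\eps^{-4d}r^k),\label{eq:r3}\\
\Mass(\partial V)+\rho^{-1}(\Mass(V)+\Mass(Y))&\leq C(L+\eps^{-4d}r^k).\label{eq:r4}
\end{align}
If $W$ vanishes in $U$, we can take $V=Y=0$ and $|\nu|\leq C\eps\|S\|(U)$.
\end{lemma}

\begin{proof}
Denote restriction to $B$ by a subscript. By slicing and Chebyshev's inequality, we can choose $t$ such that $F_B$ is integral, $S_B$ and $W_B$ are normal, and, with $w:=\partial W_B-S_B+F_B$,
\[
\Mass(\partial F_B)+\Mass(\partial S_B)\leq CL/r,\qquad
\Mass(w)\leq C\|W\|(U)/r\leq C\eps L,
\]
while $\mu(B_\delta\setminus B)\leq C\eps^2\mu(U)$. If $W$ vanishes in $U$, then $\mu=\|S\|$ there, and we take $\sigma=\|S\|\llcorner B$ and $\nu=\|S\|\llcorner(B_\delta\setminus B)$.

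Otherwise, apply Lemma \ref{le:approx} in normal coordinates to write $S_B=Z+R+\partial\Lambda$. Put
\[
\Gamma:=F_B-Z,\qquad K:=W_B-\Lambda,\qquad R':=R+w .
\]
Then $\Gamma$ is integral and $\partial K=R'-\Gamma$. In particular $\partial R'=\partial\Gamma$. With $h:=\eps^4r$ and $e:=\eps L+\eps^{-4d}r^k$, we have
\begin{equation}
\label{eq:errors}
\Mass(R')+h\Mass(\partial\Gamma)+\Mass(\Lambda)/\rho\leq Ce .
\end{equation}

Apply (F2) with mesh $h$ to $K$, $R'$, $\Gamma$ and $\partial\Gamma$. Split the coefficients of $PK$ into integer and fractional parts, $PK=K_0+K_1$. At most $C(r/h)^n$ cells occur, so
\begin{equation}
\label{eq:fractional}
\Mass(\partial K_1)+\Mass(K_1)/\rho\leq C(r/h)^nh^k\leq Ce .
\end{equation}
Define $V:=K_0-H\Gamma$ and $Y:=\partial HK$. The homotopy identity in (F2) gives
\begin{align*}
F+\partial V&=F\llcorner(M\setminus B)+Z+PR'-\partial K_1+H\partial\Gamma,\\
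W-V-Y&=W\llcorner(M\setminus B)+\Lambda+K_1+HR' .
\end{align*}

Let $\sigma:=(1+\eps)^{-2}\|Z\|$. The factor compensates for the use of coordinates, so that (\ref{eq:r2}) follows from Lemma \ref{le:approx}. Let $\nu$ be the sum of $\|Z\|-\sigma$, of $\mu\llcorner(B_\delta\setminus B)$, and of the contributions of the last three terms on each of the two lines above. Then (\ref{eq:r1}) holds, and (\ref{eq:r3}) follows from (\ref{eq:errors}), (\ref{eq:fractional}) and (F2).

Finally, $\Mass(K)/\rho$, $\Mass(\partial K)$ and $\Mass(\Gamma)$ are at most $C(L+e)$. Together with (F2) and the formula for $F+\partial V$, this gives (\ref{eq:r4}).
\end{proof}

\subsection{Switching on a replacement}

The real cycle $Y$ can be switched on by multiplying it by a scalar. For $V$ we need a path of integral currents. Dilations are not continuous in mass, so we use the following construction, which is in the spirit of \cite[4.5]{pitts}.

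\begin{lemma}
\label{le:functions}
There are $1$-Lipschitz functions $u_\theta:[-\frac12,\frac12]\to[0,1]$, $\theta\in[0,1]$, with $u_0\equiv0$ and $u_1\equiv1$, and with the following property. If $|\theta-\theta'|\leq4^{-j}$, then $u_\theta=u_{\theta'}$ outside two intervals of length $2^{1-j}$.
\end{lemma}

\begin{proof}
For $a,b\in[0,1)$ with binary digits $a_i,b_i$, let $z(a,b)\in[0,1)$ be the number with digits $2a_i+b_i$ in base four. The function $z$ is nondecreasing in each variable. Put
\[
u_\theta(t):=2\,\mathcal{L}^1\left\{c\in[\tfrac14,\tfrac34)\,\middle|\,z(c+\tfrac t2,c-\tfrac t2)<\theta\right\}.
\]
If $c$ belongs to this set for $t$, then $c-|t-t'|/2$ belongs to it for $t'$, unless it is less than $\frac14$. Hence $u_\theta$ is $1$-Lipschitz. If $0\leq\theta'-\theta\leq4^{-j}$, the set $\{\theta\leq z<\theta'\}$ lies in two dyadic squares of side $2^{-j}$. On each of them, $a-b$ ranges over an interval of length $2^{1-j}$.
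\end{proof}

\begin{lemma}
\label{le:switch}
Let $k\geq1$ and let $V$ be an integral $(k+1)$-current supported in $U$. There is an $\mathbf{N}$-continuous path of integral currents $V(\theta)$ supported in $U$, with $V(0)=0$, $V(1)=V$ and
\[
\Mass(\partial V(\theta))+\Mass(V(\theta))/\rho\leq C\theta\left(\Mass(\partial V)+\Mass(V)/\rho\right).
\]
\end{lemma}

\begin{proof}
We work in normal coordinates and assume $V\neq0$. Almost every unit vector $e$ is orthogonal to almost none of the tangent planes of $V$ and $\partial V$. For such $e$, the images of $\|V\|$ and $\|\partial V\|$ under $z\mapsto e\cdot z$ have no atoms. Thus thin slabs orthogonal to $e$ have uniformly small measure.

The maps $\phi_\theta(z):=u_\theta(e\cdot z/(8r))\,z$ are $2$-Lipschitz on $U$. Two of them with nearby parameters agree outside two thin slabs. So $(\phi_\theta)_\#V$ is an $\mathbf{N}$-continuous path from $0$ to $V$.

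Let $f(\theta)$ be the left-hand side of the asserted inequality for this path. Then $f\leq Cf(1)$. The function $\tilde f(\theta):=\theta f(1)+\max_{[0,\theta]}f$ is continuous and strictly increasing, and we take $\tilde f/\tilde f(1)$ as the new parameter.
\end{proof}

\section{Simultaneous minimization}
\label{se:minimization}

\begin{proof}[Proof of Theorem \ref{th:minimization}]
It suffices to obtain the factor $1+C\eps$, for all small $\eps$.

\emph{Step 1: a real family.} By (F4), we may perturb each $W_x$ by an arbitrarily small amount in $\mathbf{N}$, so that it has bounded density ratios and is supported in $G_s$. Choose a finite partition of unity $\psi_i$ on $X$, subordinate to small neighborhoods of points $x_i$, and put
\[
W(x):=\sum_i\psi_i(x)W_{x_i},\qquad S(x):=F(x)+\partial W(x).
\]
The map $W$ is $\mathbf{N}$-continuous, and the density ratios of $W(x)$ and $\partial W(x)$ are bounded uniformly in $x$. If the perturbations and the neighborhoods are small enough, convexity and (F5) give
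\begin{equation}
\label{eq:S}
\Mass(S(x))\leq A_0:=A+s^k,\qquad\Fill(S(x))\leq A_\flat+s^{k+1}.
\end{equation}
We will change $F$ and $W$ finitely many times while keeping $S$ fixed.

\emph{Step 2: the inductive statement.} For $l\geq0$ put
\[
r_l:=2^{-l}s,\qquad\eps_l:=2^{-l/(8d+2)}\eps,\qquad\Theta_l:=\eps_l^{-4d-1}r_l^k,
\]
and define $\rho_l$ and $\delta_l$ as in (\ref{eq:scales}). If $s_0$ is small, Section \ref{se:ball} applies at all these scales. Since $k\geq1$, the sequence $\eps_l\Theta_l$ is decreasing, and
\begin{equation}
\label{eq:sums}
\sum_l\eps_l\leq C\eps,\qquad\sum_l\Theta_l\leq C\eps^{-4d-1}s^k .
\end{equation}

At scale $l$, write $\mu_x:=\|F(x)\|+\rho_l^{-1}\|W(x)\|$. We maintain a number $b\geq0$ and, for each $x$, a measure $g_x$, such that
\begin{align}
\mu_x(E)&\leq\|S(x)\|(E_{\delta_l})+g_x(E)+b&&\text{for all Borel sets }E,\label{eq:inv}\\
g_x(B(y,4r_l))&\leq C_1\eps_l\Theta_l&&\text{for all }y\in M.\label{eq:spread}
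\end{align}
The dimensional constant $C_1\geq1$ is fixed in Step 4, and we assume $C_1\eps\leq\frac12$. No continuity of $g_x$ is required.

We start at a large $l$, with $b=0$ and $g_x=\|\partial W(x)\|+\rho_l^{-1}\|W(x)\|$. Then (\ref{eq:inv}) is clear. By Step 1, the left-hand side of (\ref{eq:spread}) is $O(\eps_l^{-1}r_l^k)$ as $l\to\infty$, whereas $\eps_l\Theta_l=\eps_l^{-4d}r_l^k$. So (\ref{eq:spread}) holds if $l$ is large enough.

At each scale, choose a maximal $r_l$-separated subset of $M$. Divide it into at most $C$ classes, so that points of one class are at distance at least $8r_l$ from each other. We perform one round of replacements for each class.

\emph{Step 3: one round.} Let $y_1,\dots,y_J$ be the points of one class, and let $U_j=B(y_j,4r_l)$. These balls are disjoint. Triangulate $X$ so finely that for every $x$,
\begin{equation}
\label{eq:fine}
\sum_v\Big(\Mass(F(x)-F(v))+\Mass(S(x)-S(v))+\rho_l^{-1}\Mass(W(x)-W(v))\Big)\leq r_l^k,
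\end{equation}
where $v$ runs over the vertices of the smallest simplex containing $x$.

Call a pair $(v,j)$ \emph{light} if $(\mu_v+\|S(v)\|)(U_j)\leq\Theta_l$, and \emph{heavy} otherwise. For a light pair, apply Lemma \ref{le:replace} to $F(v)$ and $W(v)$ in $U_j$, using its last assertion whenever possible. This gives $V_{vj}$ and $Y_{vj}$. The right-hand sides of (\ref{eq:r3}) and (\ref{eq:r4}) are at most $C\eps_l\Theta_l$ and $C\Theta_l$. For a heavy pair, put $V_{vj}=Y_{vj}=0$.

Order the vertices, and let $t_v(x)$ be the barycentric coordinates. Divide $[0,J]$ into consecutive intervals $I_v(x)$ of lengths $Jt_v(x)$, and let $\theta_{vj}(x)$ be the length of $I_v(x)\cap[j-1,j]$. These functions are continuous, and $\sum_v\theta_{vj}=1$. With the paths from Lemma \ref{le:switch}, define
\begin{align*}
\tilde F(x)&:=F(x)+\sum_{v,j}\partial V_{vj}(\theta_{vj}(x)),\\
\tilde W(x)&:=W(x)-\sum_{v,j}\Big(V_{vj}(\theta_{vj}(x))+\theta_{vj}(x)Y_{vj}\Big).
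\end{align*}
Then $\tilde F$ is a family of integral cycles, $\tilde W$ is $\mathbf{N}$-continuous, and $\tilde F+\partial\tilde W=S$. Multiplying all $\theta_{vj}$ by a parameter in $[0,1]$ gives a homotopy from $F$ to $\tilde F$.

Fix $x$, and let $\tilde\mu_x$ be the new measure. At most $m+1$ of the intervals $I_v(x)$ have positive length. So for all but at most $m$ indices $j$, there is a vertex $v(j)$ with $\theta_{v(j)j}(x)=1$. Let $\mathcal{L}$ and $\mathcal{H}$ be the sets of such $j$ for which $(v(j),j)$ is light and heavy, respectively. For each remaining index, Lemma \ref{le:switch} and $\sum_v\theta_{vj}=1$ show that we add to $\mu_x$ a measure of mass at most $C\Theta_l$.

For $j\in\mathcal{L}$, let $B_j$ and $\nu_j$ be the ball and the measure that Lemma \ref{le:replace} gives for $(v(j),j)$. Let $B$ be the union of these balls, and abbreviate $\delta=\delta_l$. By (\ref{eq:fine}), passing between $x$ and the vertices $v(j)$ causes a total error of at most $Cr_l^k\leq C\Theta_l$. Hence (\ref{eq:r1}) and (\ref{eq:r2}) imply
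\[
\tilde\mu_x(E)\leq\mu_x(E\setminus B_\delta)+\|S(x)\|(E_\delta\cap B)+\sum_{j\in\mathcal{L}}\nu_j(E)+Cm\Theta_l .
\]
Apply (\ref{eq:inv}) to the first term. Since $(E\setminus B_\delta)_\delta\subset E_\delta\setminus B$, no part of $\|S(x)\|$ is counted twice, and we find
\begin{equation}
\label{eq:afterround}
\tilde\mu_x(E)\leq\|S(x)\|(E_\delta)+g_x(E\setminus B)+\sum_{j\in\mathcal{L}}\nu_j(E)+b+Cm\Theta_l .
\end{equation}

To count the heavy indices, apply (\ref{eq:inv}) to the union of the $U_j$ with $j\in\mathcal{H}$. With (\ref{eq:spread}) and (\ref{eq:fine}), this gives
\[
\#\mathcal{H}\,\Theta_l\leq2A_0+\#\mathcal{H}\,C_1\eps_l\Theta_l+b+r_l^k .
\]
So $\#\mathcal{H}\,\Theta_l\leq C(A_0+b)$. By (\ref{eq:spread}), the balls $U_j$ with $j\notin\mathcal{L}$ have total $g_x$-measure at most $CC_1\eps_l(A_0+b)+m\Theta_l$. Consequently, (\ref{eq:afterround}) shows that (\ref{eq:inv}) holds after the round with
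\begin{align}
\tilde g_x&:=g_x\llcorner\Big(M\setminus\bigcup_{j=1}^JB(y_j,r_l)\Big)+\sum_{j\in\mathcal{L}}\nu_j,\label{eq:newg}\\
\tilde b&:=b+CC_1\eps_l(A_0+b)+Cm\Theta_l.\label{eq:newb}
\end{align}

\emph{Step 4: the next scale.} The balls of radius $r_l$ from all classes cover $M$. By (\ref{eq:newg}), after the last round at scale $l$, the measure $g_x$ is therefore at most the sum of the $\nu_j$ created at this scale. This sum gives mass at most $C_2\eps_l\Theta_l$ to every ball of radius $4r_l$, where $C_2\geq1$ is dimensional and independent of $C_1$.

When we pass from $l$ to $l-1$, both $\rho_l$ and $\delta_l$ increase, so (\ref{eq:inv}) remains true. Balls of radius $4r_{l-1}$ then have $g_x$-measure at most $CC_2\eps_{l-1}\Theta_{l-1}$. The rounds at the new scale add at most $C_2\eps_{l-1}\Theta_{l-1}$. Thus (\ref{eq:spread}) holds at all times with $C_1:=(C+1)C_2$.

\emph{Step 5: conclusion.} Let $F'$ and $W'$ be the result after the last round at scale $0$. Nontrivial replacements take place only in balls that meet the support of some $W(v)$. So in one round, the union of the supports of the $W(x)$ spreads by a distance of at most $8r_l$. All changes therefore take place in $G_{Cs}$.

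By (\ref{eq:newb}) and (\ref{eq:sums}),
\[
b\leq C\eps A_0+C\eps^{-4d-1}ms^k,
\]
independently of the starting scale. At scale $0$, at most $Cs^{-n}\Vol(G_{Cs})$ of the balls $U_j$ meet the support of some $W(v)$. In the others, we used the last assertion of Lemma \ref{le:replace}. Hence
\[
|g_x|\leq C\eps A_0+C\eps^{-4d}s^{-d}\Vol(G_{Cs}).
\]
Now (\ref{eq:inv}) with $E=M$ yields
\[
\Mass(F'(x))+\frac{\Mass(W'(x))}{\eps s}\leq(1+C\eps)A+C_\eps\left(s^{-d}\Vol(G_{Cs})+ms^k\right).
\]
This proves the mass bound. Since $F'=S-\partial W'$, the filling bound follows from (\ref{eq:S}), after enlarging $C_\eps$.
\end{proof}

\section{The Weyl law for Euclidean domains}
\label{se:domains}

From now on, $d\geq2$ is even.

\subsection{Transplanting a family}

We first move a family from a cube to a manifold, without control on the mass outside some prescribed pieces. Let $M$ be closed, connected and oriented, with a smooth triangulation. By a \emph{box} we mean a closed parallelepiped in the interior of an $n$-simplex, with respect to the affine structure of that simplex.

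\begin{lemma}
\label{le:transplant}
Let $Q\subset\R^n$ be an open cube, and let $\Phi:X\to\Cyc_k(Q)$ be a family with $X$ connected. Let $D_1,\dots,D_J\subset M$ be disjoint boxes, $J\geq1$, and let $f_i:D_i\to Q$ be orientation preserving affine embeddings. After an arbitrarily small common translation of the $f_i$, there is a family $F:X\to\Cyc_k(M)$ of null-homologous cycles such that $F(x)=(f_i^{-1})_\#\Phi(x)$ in the interior of each $D_i$. In particular, $\lambda(F)=\lambda(\Phi)$.
\end{lemma}

\begin{proof}
Subdivide the triangulation so that $\bigcup_iD_i$ is a full subcomplex, and send the other vertices to generic points of $Q$. This extends the $f_i$ to a piecewise affine map $f:M\to Q$ that is injective on every $n$-simplex $\Delta$.

For almost every small translation of $f$, the sets $f(\partial\Delta)$ are $\|\Phi(x)\|$-null for all $x$ in a given countable dense set. By continuity in mass, they are then null for all $x$. For $T=\Phi(x)$, put
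\[
f^*T:=\sum_\Delta\pm\,(f|_\Delta)^{-1}_\#\big(T\llcorner f(\Delta)\big),
\]
with the sign of the Jacobian of $f$ on $\Delta$. This current is integer rectifiable, and it depends continuously on $x$ in mass.

To see that it is a cycle, mollify $T$. Near $f(M)$ this gives the current of a smooth closed $d$-form $\xi$. The formula above takes that current to the current of $f^*\xi$, which is closed because $f$ is Lipschitz. Since $\|T\|(f(\partial\Delta))=0$, these cycles converge weakly to $f^*T$ as the mollification parameter tends to zero.

By (F5), the homology class of $f^*\Phi(x)$ is independent of $x$. We obtain $F$ by subtracting a representative of this class in the $k$-skeleton of the original triangulation, which misses the boxes. The last assertion follows from (L2).
\end{proof}

\subsection{Sweepouts of optimal order}

\begin{proposition}
\label{pr:order}
For every $p\geq1$, the unit cube has a $p$-sweepout whose members satisfy $\Mass\leq Cp^{d/n}$ and $\Fill\leq Cp^{(d-1)/n}$.
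\end{proposition}

\begin{proof}
For $\theta\in[0,1]^d$, restrict to the open unit cube the graph
\[
\left\{y\,\middle|\,y_{k+i}=u_{\theta_i}(y_1-\tfrac12),\ i=1,\dots,d\right\}.
\]
By Lemma \ref{le:functions}, this relative cycle is continuous in mass as a function of $\theta$. It vanishes for $\theta\in\partial[0,1]^d$. Linear interpolation between $u_{\theta_i}$ and the constant $\theta_i$ is a flat homotopy to the family in (L4). So we have a family over $S^d$ whose class is a generator.

Sums of $p$ of these cycles form a family over the symmetric product $(S^d)^p/\mathfrak{S}_p$. The pullback of its class $\lambda$ to $(S^d)^p$ is the sum of the generators of the factors. As $d$ is even, the $p$th power of this sum is $p!$ times the top class. Also, the symmetric product is an oriented pseudomanifold, and the quotient map has degree $p!$. Hence $\lambda^p$ takes the value $\pm1$ on the fundamental cycle. We thus have a $p$-sweepout of dimension $pd$ for every coefficient ring.

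Transplant it to the torus $M=\R^n/2\Z^n$ by Lemma \ref{le:transplant}. Apply Theorem \ref{th:minimization} with $\eps=1$, $G=M$, $A=A_\flat=0$, $m=pd$ and $s=s_0p^{-1/n}$. Then restrict the result to a unit cube in the torus.
\end{proof}

\subsection{The constants}

We need the Lusternik--Schnirelmann argument in the following form.

\begin{lemma}
\label{le:LS}
Let $\Phi_i:X\to\Cyc_k(\Omega_i)$ be finitely many $p$-sweepouts with the same class $\lambda$, and let $p_i\geq1$ satisfy $\sum_ip_i\leq p$. Let $\mathcal{E}_i$ be a function on $\Cyc_k(\Omega_i)$ that is continuous in mass, and let $e_i$ be its min-max value over $p_i$-sweepouts. Then there is an $x\in X$ with $\mathcal{E}_i(\Phi_i(x))\geq e_i$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise the open sets $\{\mathcal{E}_i\circ\Phi_i<e_i\}$ cover $X$. After subdivision, they contain subcomplexes $X_i$ that still cover $X$. By the definition of $e_i$, the class $\lambda^{p_i}$ vanishes on $X_i$. The product of these classes then vanishes on $X$, which contradicts $\lambda^p\neq0$.
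\end{proof}

For $\eta\geq0$, let $w_p(\eta)$ be the min-max value of $\Mass+\eta p^{1/n}\Fill$ over the $p$-sweepouts of the unit cube.

\begin{lemma}
\label{le:cube}
The limit $a(\eta):=\lim_{p\to\infty}p^{-d/n}w_p(\eta)$ exists. It is positive, finite and nondecreasing in $\eta$.
\end{lemma}

\begin{proof}
Let $p\geq q$ and $N=\lfloor(p/q)^{1/n}\rfloor$. Restrict a $p$-sweepout to the $N^n$ open subcubes of side $1/N$, and dilate them to unit size. Dilation multiplies $\Mass$ by $N^k$ and $\Fill$ by $N^{k+1}$. Both quantities are superadditive under restriction to disjoint open sets. Since $Nq^{1/n}\leq p^{1/n}$, Lemma \ref{le:LS} gives
\[
w_p(\eta)\geq N^{d}w_q(\eta).
\]
Letting $p\to\infty$, we see that $p^{-d/n}w_p(\eta)$ converges to $\sup_qq^{-d/n}w_q(\eta)$. This supremum is positive by (L3) and finite by Proposition \ref{pr:order}. Monotonicity is clear.
\end{proof}

We define
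\[
\alpha:=a(0),\qquad\beta:=\lim_{\eta\downarrow0}a(\eta).
\]

\begin{proof}[Proof of Theorem \ref{th:domains}]
For a cube $Q_i$, put $p_i=\lfloor p\Vol(Q_i)/\Vol(\Omega)\rfloor$. By Lemma \ref{le:cube} and scaling,
\[
p^{-d/n}\omega_{p_i}(Q_i)\to\alpha\Vol(\Omega)^{-d/n}\Vol(Q_i).
\]
If finitely many disjoint open cubes $Q_i$ lie in $\Omega$, then $\omega_p(\Omega)\geq\sum_i\omega_{p_i}(Q_i)$ by Lemma \ref{le:LS}. Exhausting the volume of $\Omega$ gives the lower bound.

Next, take an open cube $Q\supset\overline\Omega$ and finitely many disjoint open cubes $Q_i\subset Q\setminus\overline\Omega$. With $p'=\lceil p\Vol(Q)/\Vol(\Omega)\rceil$, Lemma \ref{le:LS} gives
\[
\omega_{p'}(Q)\geq\omega_p(\Omega)+\sum_i\omega_{p_i}(Q_i).
\]
Therefore
\[
\limsup_{p\to\infty}p^{-d/n}\omega_p(\Omega)\leq\alpha\Vol(\Omega)^{-d/n}\Big(\Vol(Q)-\sum_i\Vol(Q_i)\Big).
\]
Because $\partial\Omega$ has measure zero, the last factor can be made arbitrarily close to $\Vol(\Omega)$.
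\end{proof}

\section{The Weyl law for closed manifolds}
\label{se:closed}

We begin by dividing $M$ into almost Euclidean pieces and a small remainder.

\begin{lemma}
\label{le:boxes}
Let $0<\gamma<\frac12$. There are disjoint boxes $D_1,\dots,D_J\subset M$, an open cube $Q\subset\R^n$, and orientation preserving affine maps $f_i$ of $D_i$ onto disjoint closed cubes $Q_i\subset Q$ of a common side $\ell$, such that each $f_i$ is $(1+\gamma)$-bi-Lipschitz for the length metrics, and
\[
\Vol\Big(M\setminus\bigcup_iD_i\Big)\leq C\gamma\Vol(M),\qquad\Vol(Q)\leq(1+C\gamma)\Vol(M).
\]
\end{lemma}

\begin{proof}
Cover almost all of $M$ by finitely many disjoint open subsets of simplices, on each of which the metric is $(1+\gamma)$-bi-Lipschitz to a constant one. In each subset, take a grid of cubes for the constant metric, of side $(1+\gamma)\ell$. Keep the cubes that lie in the subset, and shrink them concentrically to side $\ell$. For small $\ell$, the first inequality holds and $J$ is large. Disjoint copies of the $J$ cubes fit into an open cube of side $\lceil J^{1/n}\rceil(1+\gamma)\ell$.
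\end{proof}

\begin{proof}[Proof of Theorem \ref{th:closed}]
\emph{The lower bounds.} Take the boxes of Lemma \ref{le:boxes}. Put $v=J\ell^n$, so that $v\geq(1-C\gamma)\Vol(M)$, and let $q=\lfloor p/J\rfloor$. Restrict a $p$-sweepout $\Phi$ of $M$ to the boxes, and identify each box with the unit cube. For every $\eta\geq0$, Lemma \ref{le:LS} gives an $x$ such that
\[
(1+\gamma)^{k+1}\Big(\Mass(\Phi(x))+\eta(p/v)^{1/n}\Fill(\Phi(x))\Big)\geq J\ell^kw_q(\eta).
\]
For $\eta=0$ the filling term is omitted. As $p\to\infty$, the right-hand side equals $(a(\eta)+o(1))v^{k/n}p^{d/n}$. Taking $\eta=0$ and letting $\gamma\to0$, we obtain the lower bound for $\omega_p(M)$.

If the members of $\Phi$ satisfy (\ref{eq:balanced}), the filling term is at most $\eta Dv^{-1/n}p^{d/n}$. We let $p\to\infty$, then $\eta\downarrow0$, and then $\gamma\to0$. It follows that for every $D$,
\begin{equation}
\label{eq:lowerD}
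\liminf_{p\to\infty}p^{-d/n}\omega_p^D(M)\geq\beta\Vol(M)^{k/n}.
\end{equation}

\emph{The upper bounds.} Fix $\eps>0$, and choose $\eta>0$ with $a(\eta)<\beta+\eps$. Then fix a small $\gamma$, and apply Lemma \ref{le:boxes}. Below, $c$ denotes constants that may depend on all these choices, but not on $p$ or $x$.

For large $p$, Lemma \ref{le:cube} provides a $p$-sweepout $\Phi:X\to\Cyc_k(Q)$, with $X$ connected and of dimension $pd$, such that
\begin{equation}
\label{eq:test}
\Mass(\Phi(x))\leq(\beta+\eps)\Vol(Q)^{k/n}p^{d/n},\qquad\Fill(\Phi(x))\leq c\,p^{(d-1)/n}.
\end{equation}
Let $F$ be the $p$-sweepout of $M$ obtained from Lemma \ref{le:transplant}. Let $D_i'$ be the interior of the box $D_i$ shrunk concentrically by the factor $1-\gamma$, and put
\[
G:=M\setminus\bigcup_iD_i' .
\]
Then $\Vol(G)\leq C\gamma\Vol(M)$. We have no useful bound on the mass of $F(x)$ in $G$. However, to apply Theorem \ref{th:minimization} we only need to improve one cycle at a time.

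Fix $x$ and write $T=\Phi(x)$. Choose $W$ with $\partial W=T$ in $Q$ and $\Mass(W)\leq c\,p^{(d-1)/n}$. Take a closed cube $Q'\subset Q$ that contains all $Q_i$ in its interior, such that $W\llcorner Q'$ is normal and $T\llcorner Q'$ is integral. Apply (F2) to these two currents, and put
\[
\hat W:=P(W\llcorner Q')+H(T\llcorner Q').
\]
This is a finite real combination of integral currents. Its boundary differs from $T\llcorner Q'$ only within distance $Ch$ of $\partial Q'$. So if the mesh $h$ is small enough, $\partial\hat W=T$ near all $Q_i$, and $\Mass(\hat W)\leq c\,p^{(d-1)/n}$.

By slicing, we can choose concentric cubes $Q_i''$ between $f_i(D_i')$ and $Q_i$ such that each $\hat W\llcorner Q_i''$ is again such a combination, and such that the slices of $\hat W$ along the $\partial Q_i''$ have total mass at most $C\Mass(\hat W)/(\gamma\ell)$. Define
\[
K:=\sum_i(f_i^{-1})_\#(\hat W\llcorner Q_i''),\qquad S_x:=\partial K .
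\]
Then $S_x=F(x)$ in every $D_i'$. Moreover, $\Fill(S_x)\leq c\,p^{(d-1)/n}$, and by (\ref{eq:test}),
\[
\Mass(S_x)\leq A:=(1+\gamma)^k(\beta+\eps)\Vol(Q)^{k/n}p^{d/n}+c\,p^{(d-1)/n}.
\]

Let $K'$ be an integral current with $\partial K'=F(x)$. The boundary of $K-K'$ is $S_x-F(x)$, which is supported in $G$. Since $k+1<n$, we can use (F3) to push $K-K'$ out of every $D_i'$ without changing this boundary. The result is a finite real combination $W_x$ of integral currents supported in $G$, with $F(x)+\partial W_x=S_x$.

Now apply Theorem \ref{th:minimization} with $m=pd$ and $s=(\gamma/p)^{1/n}$. For large $p$ we have $s\leq s_0$ and $\Vol(G_{Cs})\leq C\gamma\Vol(M)$. We obtain a $p$-sweepout $F'$ of $M$ with
\[
\Mass(F'(x))\leq A+CC_\eps(1+\Vol(M))\gamma^{k/n}p^{d/n},\qquad\Fill(F'(x))\leq c\,p^{(d-1)/n}.
\]
Hence, for all sufficiently large $D$,
\[
\limsup_{p\to\infty}\frac{\omega_p^D(M)}{p^{d/n}}\leq(1+C\gamma)(\beta+\eps)\Vol(M)^{k/n}+CC_\eps(1+\Vol(M))\gamma^{k/n}.
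\]
The left-hand side is nonincreasing in $D$. We let $D\to\infty$, then $\gamma\to0$, and finally $\eps\to0$. Together with (\ref{eq:lowerD}), this proves the first assertion. The upper bound for $\omega_p(M)$ follows because $\omega_p(M)\leq\omega_p^D(M)$.
\end{proof}

\section{Examples}
\label{se:examples}

\subsection{The error term has the right order}

Let $F$ be a $p$-sweepout of $M$ by null-homologous cycles, with $m=pd$ parameters. Each member can be reduced to zero on its own, so Theorem \ref{th:minimization} applies with $G=M$ and $A=0$. For $s=m^{-1/n}$ and large $m$, it gives a mass bound of order $m^{d/n}$. By the lower bound in Theorem \ref{th:closed}, this order cannot be improved.

\subsection{A sheet of high multiplicity}

Let $M$ be a flat torus, and let $\Sigma$ be a null-homologous integral $k$-cycle that meets a small open ball $B$ in a flat disk through the center. The disk is calibrated. So every cycle that agrees with $N\Sigma$ outside a compact subset of $B$ has mass at least $N\|\Sigma\|(B)$ in $B$. For integer coefficients, the mass that remains in a region thus cannot be bounded by its volume and the number of parameters alone, even for a constant family. This is why Theorem \ref{th:minimization} involves the competitors $F(x)+\partial W_x$.

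Moreover, $\Fill(N\Sigma)=N\Fill(\Sigma)$. With $N$ of order $p^{d/n}$, the cycle $N\Sigma$ has mass of order $p^{d/n}$, but it violates (\ref{eq:balanced}) for every fixed $D$ once $p$ is large. If such macroscopic flux does not lower the widths of the cube to leading order, in the sense that $\alpha=\beta$, then Theorem \ref{th:closed} gives the unconstrained Weyl law on every closed oriented manifold. We leave this equality open.

\end{document}
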